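\documentclass{amsart}
\usepackage{mathptmx, amssymb, enumerate, colonequals}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{theorem}

\def\Proj{\operatorname{Proj}}
\def\Spec{\operatorname{Spec}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\to{\longrightarrow}
\def\mapsto{\longmapsto}
\def\frakp{\mathfrak{p}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}

\begin{document}
\title[Gorenstein domains need not have unimodal $h$-vectors]{Standard graded Gorenstein domains\\ need not have unimodal $h$-vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an arbitrary field, we construct standard graded Gorenstein normal domains whose $h$-vector is not unimodal; this disproves a conjecture of Stanley and Hibi. We also determine how much of the conjecture survives. The $h$-vector $(h_0,\dots,h_s)$ of a standard graded Gorenstein domain with $s\ge4$ satisfies $h_0\le h_1\le h_2$, whereas the differences $h_i-h_{i-1}$ for $3\le i\le s/2$ may be any integers at all. In particular, the conjecture holds in socle degree $s$ precisely when $s\le5$. For the coordinate rings of smooth arithmetically Gorenstein curves, the differences with $4\le i\le s/2$ may still be prescribed at will. The examples come from Veronese subrings of cyclic covers of Pfaffian rings.
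\end{abstract}
\maketitle

\section{Introduction}

Let $R$ be an $\NN$-graded ring of dimension $d$, finitely generated over a field $K\colonequals R_0$. When $R$ is \emph{standard graded}, i.e., generated by $R_1$, its Hilbert series takes the form
\[
\frac{h_0+h_1z+\dots+h_sz^s}{(1-z)^d}\qquad\text{ with }\ h_s\neq0.
\]
We write $h_R(z)$ for the numerator, call $(h_0,\dots,h_s)$ the \emph{$h$-vector} of $R$, and call $s$ the \emph{socle degree}. If $R$ is Gorenstein then $h_i=h_{s-i}$, so the $h$-vector is unimodal exactly when the differences $h_i-h_{i-1}$ are nonnegative for $1\le i\le s/2$. Stanley~\cite{Stanley:logconcave} and Hibi~\cite{Hibi} conjectured that this is so for every standard graded Gorenstein domain.

Conca, Singh, and Varbaro~\cite[Theorem~4.2]{CSV} found Gorenstein normal domains with nonunimodal $h$-vector among the invariant rings of special orthogonal groups. Those rings are integral over the subalgebra generated by their linear forms, but need further generators of higher degree, so the conjecture was left open. We show that it is false over every field. To give an explicit instance, grade the ring
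\[
K[\alpha,\ \alpha\beta,\ \alpha\beta^5,\ \alpha\beta^{25},\ \alpha^6\beta^{275},\ \alpha^{13}\beta^{2475}]\ \subseteq\ K[\alpha,\beta]
\]
by the exponent of $\alpha$. Its thirteenth Veronese subring is a standard graded Gorenstein domain with $h$-vector
\[
(1,\ 343,\ 596,\ 595,\ 596,\ 343,\ 1).
\]

The failure is as extensive as it can be. The inequalities $h_0\le h_1\le h_2$ always hold when $s\ge4$, but our main result, Theorem~\ref{theorem:main}, says that \emph{every} list of integers occurs as
\[
h_3-h_2,\quad h_4-h_3,\quad\dots,\quad h_{\lfloor s/2\rfloor}-h_{\lfloor s/2\rfloor-1}
\]
for a standard graded Gorenstein domain of socle degree $s$. If one gives up control of the first of these differences, the ring can be taken to be normal, with $\Proj R$ a smooth curve.

The construction starts with a Gorenstein ring $S$, adjoins a root $x$ of large degree $e$, and passes to a Veronese subring of order congruent to $1$ modulo $e$. For suitable parameters the result is Gorenstein and standard graded, and the middle of its $h$-vector records $h_S(z)$ modulo $1+z+\dots+z^{e-1}$. No positivity survives this reduction: rings of codimension three already yield every pattern that symmetry allows.

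The Veronese construction is carried out in Section~\ref{section:veronese}, and Section~\ref{section:pfaffian} supplies the rings $S$ to which it is applied. Section~\ref{section:h:vector} reviews earlier work on the conjecture, and contains the main theorem, the matching positive result, and explicit examples.

\section{Cyclic covers and Veronese subrings}
\label{section:veronese}

Throughout, $K$ is an arbitrary field, and a \emph{graded ring} is an $\NN$-graded ring finitely generated over its degree zero component $K$. We use $H_R(n)\colonequals\dim_KR_n$ for the Hilbert function, and $h_n(R)$ for the coefficient of $z^n$ in $h_R(z)$. For a positive integer $e$, set
\[
[e]\colonequals1+z+\dots+z^{e-1}.
\]

We recall some facts about the $a$-invariant, see~\cite[\S3.6 and~\S4.4]{Bruns:Herzog}. If $f$ is a homogeneous nonzerodivisor of positive degree in a graded ring $B$, then $B$ is Gorenstein if and only if $B/fB$ is, and in that case $a(B/fB)=a(B)+\deg f$. A standard graded Cohen-Macaulay ring $S$ has socle degree $a(S)+\dim S$, and $H_S(n)$ agrees with the Hilbert polynomial for $n>a(S)$. The Veronese subring $B^{(q)}\colonequals\bigoplus_nB_{nq}$ is graded by placing $B_{nq}$ in degree $n$. By~\cite[\S3.1]{Goto:Watanabe}, if $B$ is Cohen-Macaulay then so is $B^{(q)}$, with canonical module $(\omega_B)^{(q)}$. Hence, if $B$ is Gorenstein with $a(B)=kq$, then $B^{(q)}$ is Gorenstein with $a$-invariant $k$.

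\begin{theorem}
\label{theorem:veronese}
Fix integers $d\ge1$, $e\ge k\ge2$, and $m\ge\kappa\ge1$, and set
\[
q\colonequals me+1\qquad\text{ and }\qquad N\colonequals km-\kappa+1.
\]
Let $T$ be a graded Gorenstein ring of dimension $d+1$, generated by $T_1$ and a nonzerodivisor $x$ of degree $e$, such that $S\colonequals T/xT$ has $a$-invariant $k+\kappa e$. Let $f\in K[T_1]$ be a form of degree $Ne$, possibly zero, such that $x^N-f$ is a nonzerodivisor. Set
\[
B\colonequals T/(x^N-f)\qquad\text{ and }\qquad R\colonequals B^{(q)}.
\]
Then $R$ is a standard graded Gorenstein ring of dimension $d$ and socle degree $s\colonequals k+d$. Moreover, if
\[
h_S(z)\ \equiv\ w_0+w_1z+\dots+w_{e-1}z^{e-1}\mod[e]
\]
in $\ZZ[z]$, then there is an integer $c$ such that $h_n(R)=w_n+c$ for $d+1\le n\le s-d-1$.
\end{theorem}

\begin{proof}
The ring $B$ is Gorenstein of dimension $d$, with
\[
a(B)\ =\ a(S)-e+Ne\ =\ k+kme\ =\ kq,
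\]
so $R$ is Gorenstein of dimension $d$ with $a(R)=k$.

Since $x^N=f$ in $B$, this ring is spanned by the products $x^iu_1\cdots u_r$ with $0\le i\le N-1$ and $u_j\in T_1$. Suppose such a product has degree $nq$, where $n\ge1$. We claim that $i\le nm$. If $n\ge k$, this holds since $i\le N-1<km$. If $n<k$, it follows from $ie\le nq=nme+n$ and $n<e$. We may thus write $i=i_1+\dots+i_n$ with $0\le i_j\le m$. Grouping each $x^{i_j}$ with $q-i_je$ of the linear factors expresses the product as a product of $n$ elements of $B_q$. Hence $R$ is standard graded, and its socle degree is $k+d$.

The Hilbert series of $B$ is that of $S$ multiplied by $(1-z^{Ne})/(1-z^e)$, so
\[
H_R(n)\ =\ \sum_{i=0}^{N-1}H_S(nq-ie).
\]
Assume that $1\le n\le k-1$. Then $nq-ie$ is negative for $i>nm$, while $nm\le km-m\le N-1$. Substituting $j=nm-i$ gives
\begin{equation}
\label{equation:hilbert}
H_R(n)\ =\ \sum_{j=0}^{nm}H_S(n+je)\qquad\text{ for }\ 1\le n\le k-1.
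\end{equation}
The ring $S$ is standard graded; let $P$ be its Hilbert polynomial, which has degree $d-1$. For $j>\kappa$ one has $n+je>k+\kappa e=a(S)$. Since $nm\ge\kappa$, it follows that
\[
H_R(n)\ =\ \sum_{j=0}^{\kappa}H_S(n+je)\ +\sum_{j=\kappa+1}^{nm}P(n+je).
\]
As $P(n+je)$ has total degree $d-1$ in $n$ and $j$, the second sum is given, for all $n\ge1$, by a polynomial in $n$ of degree at most $d$. The $d$-th difference of this polynomial is a constant $c_0$.

Now $h_n(R)$ is the $d$-th backward difference of $H_R$ at $n$, and so involves only the values $H_R(n-d),\dots,H_R(n)$. Therefore, for $d+1\le n\le k-1$,
\[
h_n(R)\ =\ c_0+\sum_{j=0}^{\kappa}h_{n+je}(S)\ =\ c_0+\sum_{j\ge0}h_{n+je}(S),
\]
where the second equality holds because $n+(\kappa+1)e$ exceeds the socle degree $d+k+\kappa e$ of $S$. Finally, write $h_S(z)=\sum_iw_iz^i+[e]\,g(z)$. Since $z[e]\equiv[e]$ modulo $z^e-1$, one has
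\[
h_S(z)\ \equiv\ \sum_{i=0}^{e-1}\big(w_i+g(1)\big)z^i\mod z^e-1.
\]
This says that $\sum_{j\ge0}h_{n+je}(S)=w_n+g(1)$ for $0\le n\le e-1$, which completes the proof.
\end{proof}

We have two ways of obtaining domains from the theorem. For the first, note that a standard graded Cohen-Macaulay ring of dimension at least two, whose $\Proj$ is smooth over $K$, is a normal domain and remains so upon extending the field. Indeed, it satisfies Serre's criterion, and has no nontrivial idempotents.

\begin{lemma}
\label{lemma:smooth}
In Theorem~\ref{theorem:veronese}, suppose that $d\ge2$, that $T=S[x]$ is a polynomial ring over $S$, and that $N$ is nonzero in $K$. If $\Proj S$ is smooth and $f$ defines a smooth divisor on it, then $\Proj R$ is smooth, and $R$ is a normal domain.
\end{lemma}

\begin{proof}
Since $x$ is integral over $S$, the scheme $\Proj R=\Proj B$ is covered by the spectra of the rings
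\[
{[B_u]}_0\ =\ {[S_u]}_0[\xi]\big/\big(\xi^N-f/u^{Ne}\big),
\]
where $u\in S_1$ is nonzero and $\xi=x/u^e$. These are smooth by the Jacobian criterion.
\end{proof}

The range of indices in Theorem~\ref{theorem:veronese} is widest when $d=1$. The second method retains this range, by lifting $R$ to a domain of dimension two.

\begin{lemma}
\label{lemma:lift}
In Theorem~\ref{theorem:veronese}, suppose that $d=1$, that $f=0$, and that $T$ is a domain with a system of parameters $x,y$, where $y\in T_1$. For $t$ an indeterminate of degree $q$, set
\[
C\colonequals T[t]/(x^N-y^{Ne-q}\,t).
\]
Then $C$ is a domain, and $C^{(q)}$ is a standard graded Gorenstein domain of dimension two with the same $h$-vector as $R$.
\end{lemma}

\begin{proof}
Note that $Ne>q$, since $N\ge m+1$ and $e\ge2$. The ring $C$ is Cohen-Macaulay of dimension two, and each of
\[
C/tC\ =\ B\qquad\text{ and }\qquad C/yC\ =\ \big(T/(x^N,y)\big)[t]
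\]
has dimension one, so $t$ and $y$ are nonzerodivisors. Thus $C$ embeds in $C_y\cong T_y$, and is a domain. The element $t$ has degree one in $C^{(q)}$, and $C^{(q)}/tC^{(q)}=B^{(q)}=R$. The remaining assertions follow from Theorem~\ref{theorem:veronese}.
\end{proof}

\section{Pfaffian rings}
\label{section:pfaffian}

In order to cover all fields, we use Bertini's theorem in the form below. It is classical when $K$ is infinite, and follows from Poonen's theorem~\cite[Theorem~1.2]{Poonen} when $K$ is finite.

\begin{theorem}[Bertini, Poonen]
\label{theorem:bertini}
Let $S$ be a standard graded ring, $U$ a smooth equidimensional open subset of $\Proj S$, and $Z$ a finite set of closed points of $\Proj S$. For each sufficiently large integer $\delta$, there is an element of $S_\delta$ that vanishes at no point of $Z$, and whose zero scheme in $U$ is either empty or smooth of codimension one.
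\end{theorem}

Let $X$ be an alternating matrix of indeterminates of odd size $\ell=2\mu+1\ge3$, and let $I$ be the ideal of $K[X]$ generated by the Pfaffians of size $2\mu$. By Buchsbaum and Eisenbud~\cite{Buchsbaum:Eisenbud}, the ring $K[X]/I$ is Gorenstein of codimension three, with free resolution
\begin{equation*}
0\to K[X]\to K[X]^\ell\stackrel{X}{\to}K[X]^\ell\to K[X],
\end{equation*}
the outer maps being given by the signed Pfaffians. The scheme $\Spec K[X]/I$ is smooth at matrices of rank $\ell-3$, and the matrices of smaller rank, if any, have codimension ten in $\Spec K[X]$.

Stanley~\cite[Theorem~4.2]{Stanley:hilbert} used this resolution to show that Gorenstein $h$-vectors in codimension three are unimodal. The entries of the matrix that one would need for a nonunimodal $h$-vector have degrees that are too small, often negative. If only the residue of the $h$-polynomial modulo $[e]$ matters, we are free to raise those degrees.

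\begin{proposition}
\label{proposition:pfaffian}
Let $w(z)=w_0+\dots+w_sz^s$ be a polynomial with integer coefficients such that $w_0=1$ and $w_i=w_{s-i}$ for each $i$. For each integer $e\ge2$, there is a standard graded Gorenstein ring $S$ of dimension two, with $\Proj S$ smooth over $K$, such that
\[
h_S(z)\equiv w(z)\mod[e],
\]
and such that $S$ has socle degree $s+\kappa e$ for a positive integer $\kappa$.
\end{proposition}

\begin{proof}
Set $\sigma\colonequals s+3$ and $F(z)\colonequals(1-z)^3w(z)$. Then $F(0)=1$ and $z^\sigma F(1/z)=-F(z)$, so
\[
F(z)\ =\ 1-\sum_{i=1}^\ell z^{b_i}+\sum_{i=1}^\ell z^{\sigma-b_i}-z^\sigma
\]
for a list of integers $b_1,\dots,b_\ell$ with $0<b_i<\sigma$. Appending the pair $1,\ \sigma-1$ to the list does not change this expression, so we may assume that $\ell\ge3$. The equation $F'(1)=0$ reads
\[
2(b_1+\dots+b_\ell)\ =\ (\ell-1)\sigma.
\]
If $\sigma$ is odd, this forces $\ell$ to be odd; if $\sigma$ is even, we arrange for $\ell$ to be odd by appending $\sigma/2$ if needed. Thus $\ell=2\mu+1$ and $\sum b_i=\mu\sigma$.

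Let $E\ge\sigma$ be a multiple of $e$. For $X$ and $I$ as above, assign to the entry $x_{ij}$ the degree
\[
\delta_{ij}\colonequals\sigma-b_i-b_j+E,
\]
which is at least two. The Pfaffian omitting the $i$-th row and column is then homogeneous of degree
\[
\mu(\sigma+E)-\sum_{j\neq i}b_j\ =\ b_i+\mu E.
\]
Consequently, the second syzygy module in the resolution of $K[X]/I$ has generators in degrees $\sigma-b_i+(\mu+1)E$, and the third in degree $\sigma+\ell E$.

Let $Q$ be the standard graded polynomial ring in variables $u_{ijr}$ and $v_{ijr}$, for $1\le i<j\le\ell$ and $1\le r\le5$, and consider the degree-preserving homomorphism
\[
K[X]\to Q,\qquad x_{ij}\mapsto\sum_{r=1}^5u_{ijr}\,v_{ijr}^{\,\delta_{ij}-1}.
\]
It is flat, being a tensor product of inclusions of the principal ideal domains $K[x_{ij}]$ in polynomial rings. It is smooth away from the sets $v_{ij1}=\dots=v_{ij5}=0$, each of which has codimension five. By flatness, $A\colonequals Q/IQ$ is Gorenstein of codimension three, and
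\[
(1-z)^3h_A(z)\ =\ 1-\sum_{i=1}^\ell z^{b_i+\mu E}+\sum_{i=1}^\ell z^{\sigma-b_i+(\mu+1)E}-z^{\sigma+\ell E}.
\]
The right hand side is congruent to $F(z)$ modulo $z^e-1$. Since $[e]$ is monic, divides $z^e-1$, and is coprime to $1-z$, we conclude that $h_A(z)\equiv w(z)$ modulo $[e]$. The socle degree of $A$ is $s+\ell E$. The nonsmooth locus of $\Spec A$ has codimension at least five in $\Spec Q$, so the nonsmooth locus of $\Proj A$ has codimension at least two in $\Proj A$.

It remains to lower the dimension. Apply Theorem~\ref{theorem:bertini} with $U$ the smooth locus of $\Proj A$, with $Z$ containing a point on each irreducible component of $\Proj A$ and of its nonsmooth locus, and with $\delta\equiv1\bmod e$. The resulting form is a nonzerodivisor, and the nonsmooth locus of its zero scheme again has codimension at least two. Killing the form multiplies the $h$-polynomial by $[\delta]$, which is $1$ modulo $[e]$, and raises the socle degree by $\delta-1$, which is a multiple of $e$. Repeat this until a ring $S$ of dimension two is reached; the nonsmooth locus of the curve $\Proj S$ is then empty.
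\end{proof}

\section{The shape of the \texorpdfstring{$h$}{h}-vector}
\label{section:h:vector}

For Gorenstein rings that are not domains, unimodality has long been known to fail. Stanley~\cite[Example~4.3]{Stanley:hilbert} gave an Artinian example with $h$-vector $(1,13,12,13,1)$, Boij~\cite{Boij} gave examples with arbitrarily many valleys, and Holleben and Nicklasson~\cite{Holleben:Nicklasson} proved a ``roller coaster'' theorem for Artinian Gorenstein algebras. Domains were expected to behave better, see~\cite[Conjecture~4(a)]{Stanley:logconcave} and~\cite[Conjecture~1.5]{Hibi}:

\begin{conjecture}[Stanley, Hibi]
\label{conjecture}
If $R$ is a standard graded Gorenstein domain of socle degree $s$, then $h_0\le h_1\le\dots\le h_{\lfloor s/2\rfloor}$.
\end{conjecture}

For normal affine semigroup rings this is a theorem of Adiprasito, Papadakis, and Petrotou~\cite{APP}, following work of Athanasiadis~\cite{Athanasiadis} and of Bruns and R\"omer~\cite{Bruns:Roemer}. Frobenius methods give further positive results in characteristic two~\cite{AKOPP}; for instance, Hibi and Miyashita~\cite{Hibi:Miyashita} prove unimodality for $F$-pure Gorenstein rings of characteristic two. In the other direction, the nonunimodal Gorenstein normal domains of Musta\c t\u a and Payne~\cite{Mustata:Payne}, like those of~\cite{CSV}, are not standard graded. Ferroni~\cite{Ferroni} recently found standard graded normal affine semigroup rings with nonunimodal $h$-vector, which are not Gorenstein, as well as Gorenstein ones for which the $h$-vector is unimodal but not log-concave. Conjecture~\ref{conjecture} itself is recorded as open in~\cite{Hibi:Miyashita}.

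We begin with the part of the conjecture that is true. In characteristic zero the inequality below goes back to Stanley~\cite{Stanley:domain}, who used a result of Eisenbud and Harris. To treat all fields we use Kneser's theorem for field extensions, due to Hou, Leung, and Xiang~\cite{HLX} in the separable case, and to Bachoc, Serra, and Z\'emor~\cite{BSZ} in general: if $V$ and $W$ are nonzero finite-dimensional $K$-subspaces of an extension field $L$, then
\[
\dim_KVW\ \ge\ \dim_KV+\dim_KW-\dim_KL',
\]
where $VW$ is the span of the products, and $L'$ is the subfield $\{\lambda\in L\ |\ \lambda VW\subseteq VW\}$.

\begin{proposition}
\label{proposition:kneser}
Let $R$ be a standard graded Gorenstein domain of socle degree $s$. Then $h_0\le h_1\le h_i$ for each $i$ with $1\le i\le s-1$.
\end{proposition}

\begin{proof}
We may assume that $s\ge2$, so that $\dim R\ge1$ and $h_1\ge1=h_0$. We first reduce to dimension one by a generic hyperplane section, as in~\cite{Hochster}. Suppose $\dim R\ge2$, let $u_1,\dots,u_r$ be a basis for $R_1$, and set $\theta\colonequals\sum t_ju_j$ in the polynomial ring $R[t]=R[t_1,\dots,t_r]$. No minimal prime $\frakp$ of $u_1R$ contains $R_1$, so $\theta\notin\frakp R[t]$, and $(u_1,\theta)$ has height two. Hence $u_1$ is a nonzerodivisor on the Cohen-Macaulay ring $R[t]/(\theta)$. Inverting $u_1$ yields a polynomial ring over $R_{u_1}$, so $R[t]/(\theta)$ is a domain. Tensoring over $K[t]$ with $K(t)$, we obtain a standard graded Gorenstein domain over $K(t)$ of smaller dimension, with the same $h$-vector.

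Assume now that $\dim R=1$, and let $y$ be a nonzero linear form. Then $L\colonequals{[R_y]}_0$ is a field of degree $h_0+\dots+h_s$ over $K$. For $V\colonequals R_1/y$, the space $V^n=R_n/y^n$ has dimension $h_0+\dots+h_n$. Let $L'$ be the field stabilizing $V^i$. It also stabilizes $V^{s-1}=V^iV^{s-1-i}$, so $L/V^{s-1}$ is a vector space over $L'$. This space has dimension $h_s=1$ over $K$, and therefore $L'=K$. Kneser's theorem gives
\[
h_i\ =\ \dim_KV^i-\dim_KV^{i-1}\ \ge\ \dim_KV-1\ =\ h_1.\qedhere
\]
\end{proof}

Thus the first two inequalities of Conjecture~\ref{conjecture} hold, and the conjecture is true for $s\le5$. The remaining inequalities fail, independently of each other and by arbitrary amounts:

\begin{theorem}
\label{theorem:main}
Let $K$ be a field, let $s\ge6$, and let $g_3,\dots,g_{\lfloor s/2\rfloor}$ be arbitrary integers.
\begin{enumerate}[\ \rm(1)]
\item There exists a standard graded Gorenstein domain $R$ over $K$, of dimension two and socle degree $s$, such that
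\[
h_i(R)-h_{i-1}(R)\ =\ g_i\qquad\text{ for }\ 3\le i\le\lfloor s/2\rfloor.
\]
\item There exists a standard graded Gorenstein normal domain $R$ over $K$, of dimension two and socle degree $s$, such that $\Proj R$ is smooth and
\[
h_i(R)-h_{i-1}(R)\ =\ g_i\qquad\text{ for }\ 4\le i\le\lfloor s/2\rfloor.
\]
\end{enumerate}
In either case, $R$ remains a domain over every extension field of $K$. In particular, over every field, Conjecture~\ref{conjecture} fails for each $s\ge6$, and fails for normal domains for each $s\ge8$.
\end{theorem}

\begin{proof}
Let $w(z)=\sum_{i=0}^sw_iz^i$ be determined by $w_0=w_1=w_2=1$, by $w_i-w_{i-1}=g_i$ for $3\le i\le\lfloor s/2\rfloor$, and by $w_i=w_{s-i}$. Fix an integer $e>s$.

(1) Proposition~\ref{proposition:pfaffian} provides a standard graded Gorenstein ring $A$ of dimension two, with $\Proj A$ smooth, such that $h_A\equiv w$ modulo $[e]$ and the socle degree is $s+\kappa_0e$. In particular, $A$ is a domain over every extension of $K$. Let $y\in A_1$ be nonzero. By Theorem~\ref{theorem:bertini}, for some $j\ge1$ there is a form $v$ of degree $je+1$ that vanishes at none of the finitely many zeros of $y$ in $\Proj A$; then $y,v$ is a system of parameters. For $x$ an indeterminate of degree $e$, set
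\[
T\colonequals A[x]/(y^{(j-1)e+1}x-v).
\]
This ring is Gorenstein of dimension two, and $T/(x,y)=A/(y,v)$ is Artinian, so $x$ and $y$ are nonzerodivisors. As $T_y\cong A_y$, the ring $T$ is a domain.

The quotient $S\colonequals T/xT=A/vA$ has $h$-polynomial $h_A(z)\,[je+1]$, which is congruent to $w$ modulo $[e]$. Setting $k\colonequals s-1$ and $\kappa\colonequals\kappa_0+j$, one has $a(S)=k+\kappa e$. Apply Theorem~\ref{theorem:veronese} with $d=1$, $m=\kappa$, and $f=0$, and let $R$ be the ring $C^{(q)}$ of Lemma~\ref{lemma:lift}. Then $R$ is a standard graded Gorenstein domain of dimension two and socle degree $s$, with
\[
h_n(R)\ =\ w_n+c\qquad\text{ for }\ 2\le n\le s-2.
\]
This gives the required differences. The construction commutes with extension of the field, so $R$ remains a domain under such an extension.

(2) Let $p$ be the characteristic of $K$ if this is positive, and $p=1$ otherwise. Apply Proposition~\ref{proposition:pfaffian} with $pe$ in place of $e$. Since $[e]$ divides $[pe]$, we obtain a ring $S$ with $h_S\equiv w$ modulo $[e]$, and with socle degree $s+\kappa e$, where $\kappa$ is a positive multiple of $p$. Setting $k\colonequals s-2$, one has $a(S)=k+\kappa e$.

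Let $m\ge\kappa$ be a large multiple of $p$. Then $N=km-\kappa+1$ is nonzero in $K$, and Theorem~\ref{theorem:bertini} gives a form $f\in S_{Ne}$ that defines a smooth divisor on $\Proj S$. Apply Theorem~\ref{theorem:veronese} with $d=2$ and $T=S[x]$. The resulting ring $R$ is standard graded Gorenstein of socle degree $s$, with
\[
h_n(R)\ =\ w_n+c\qquad\text{ for }\ 3\le n\le s-3.
\]
By Lemma~\ref{lemma:smooth}, $\Proj R$ is smooth, so $R$ is a normal domain over every extension of $K$.
\end{proof}

For a single valley, complete intersections suffice. The next two examples rest on the congruence
\[
[e-1]^3\ \equiv\ (-z^{e-1})^3\ \equiv\ -z^{e-3}\mod[e],
\]
and do not use Proposition~\ref{proposition:pfaffian}.

\begin{example}
\label{example:monomial}
Over any field, with $\deg u_i=1$ and $\deg x=6$, consider
\[
T\colonequals K[u_0,u_1,u_2,u_3,x]\big/\big(u_1^5-u_0^4u_2,\ \ u_2^5-u_0^4u_3,\ \ u_3^{11}-u_0^5x\big).
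\]
The quotient $T/(x,u_0)$ is Artinian, so $T$ is a complete intersection with regular sequence $x,u_0$. It is a domain since $T_{u_0}=K[u_0^{\pm1},u_1]$. The ring $S\colonequals T/xT$ has $a$-invariant $17$, and
\[
h_S(z)\ =\ [5]^2[11]\ \equiv\ [5]^3\ \equiv\ -z^3\mod[6].
\]
Theorem~\ref{theorem:veronese} applies with $d=1$, $k=5$, $e=6$, and $m=\kappa=2$, so that $q=13$ and $N=9$. Taking $y=u_0$ in Lemma~\ref{lemma:lift}, we have $C=T[t]/(x^9-u_0^{41}t)$. With $\alpha\colonequals u_0$ and $\beta\colonequals u_1/u_0$, this is the monomial ring displayed in the introduction. For $n=1,2,3$, formula~\eqref{equation:hilbert} gives the Hilbert function of $C^{(13)}/(t)$ as
\[
4+100+240,\qquad 10+125+255+2\cdot275,\qquad 20+150+265+4\cdot275,
\]
i.e., as $344$, $940$, and $1535$. Hence the Gorenstein domain $C^{(13)}$ has $h$-vector
\[
(1,\ 343,\ 596,\ 595,\ 596,\ 343,\ 1).
\]
It is a standard graded affine semigroup ring, so normality cannot be omitted from the theorem of Adiprasito, Papadakis, and Petrotou.
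\end{example}

\begin{example}
\label{example:smooth}
Isolated singularities with nonunimodal $h$-vector exist in every dimension $d\ge2$. Let $K$ have characteristic zero. In $K[u_1,\dots,u_{d+3}]$, take general forms $f_1,f_2,f_3$ of degree $d+4$, and a general form $f$ of degree $(d+4)(d+5)$. With $\deg x=d+5$, set
\[
B\colonequals K[u_1,\dots,u_{d+3},x]\big/\big(f_1,\ f_2,\ f_3,\ x^{d+4}-f\big)\qquad\text{ and }\qquad R\colonequals B^{(d+6)}.
\]
This is the situation of Theorem~\ref{theorem:veronese} and Lemma~\ref{lemma:smooth}, with $k=d+4$, $e=d+5$, $m=\kappa=1$, and $h_S(z)=[e-1]^3$. Thus $R$ is a standard graded Gorenstein normal domain of dimension $d$ and socle degree $2d+4$, with $\Proj R$ smooth, and
\[
h_{d+1}\ =\ h_{d+2}+1\ =\ h_{d+3}.
\]
For $d=2$, formula~\eqref{equation:hilbert} gives $H_R(n)=455$, $2677$, $6874$, $13045$ for $n=1,2,3,4$, so the $h$-vector is
\[
(1,\ 453,\ 1768,\ 1975,\ 1974,\ 1975,\ 1768,\ 453,\ 1).
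\]
Up to a constant, the three middle entries are $(10,15,21)+(21,15,10)$. Adding a convex sequence to its reverse is also what produces the valley in Stanley's Artinian example, and in the cyclic covers of~\cite{CSV}.
\end{example}

\begin{remark}
Since Gorenstein rings are nearly Gorenstein, Theorem~\ref{theorem:main} also disproves the extension of Conjecture~\ref{conjecture} to nearly Gorenstein domains proposed in~\cite[\S1]{Hibi:Miyashita}. Moreover, an Artinian Gorenstein algebra with the weak Lefschetz property has a unimodal $h$-vector, so there are smooth arithmetically Gorenstein curves for which no Artinian reduction has this property. Unlike the invariant rings in~\cite{CSV}, our examples have positive $a$-invariant, and hence are neither $F$-regular nor rational singularities.
\end{remark}

\begin{remark}
Proposition~\ref{proposition:kneser} shows that the range of indices in Theorem~\ref{theorem:main}\,(1) cannot be enlarged. We do not know whether the same is true of part~(2): it remains open whether $h_2\le h_3$ holds for every standard graded Gorenstein \emph{normal} domain with $s\ge6$. In particular, for normal domains, socle degrees six and seven are the only ones in which Conjecture~\ref{conjecture} is undecided.
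\end{remark}

\end{document}
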